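\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{corollarys}[lemmas]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\bl}[2]{\langle #1,#2\rangle}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\rk}{rk}

\title{A Hodge index theorem for noncommutative projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

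\begin{document}

\begin{abstract}
We prove the Hodge index theorem for every smooth noncommutative projective
surface whose numerical Grothendieck group has finite rank. More precisely, the
Serre functor acts quasi-unipotently on this group, the unipotent part is a
lattice of surface type, and its intersection form has exactly one positive
eigenvalue. Nothing is assumed about the birational class of the surface or
about commutative curves on it.

As an application we describe, in any length, the exceptional bases on such
surfaces when the Serre automorphism is unipotent. Up to mutation they are all
iterated numerical blowups of the standard bases for $\PP^2$ and
$\PP^1\times\PP^1$. From length 5 on, Bondal's equations have further solutions,
and these therefore do not come from noncommutative surfaces.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We work over an algebraically closed field $k$ of arbitrary characteristic.
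Following de Thanhoffer de V\"olcsey and Van den Bergh \cite{dTVdB}, a
\emph{Serre lattice} is a free abelian group $K$ of finite rank with a
nondegenerate bilinear form and an automorphism $s$ such that
$\bl{v}{sw}=\bl{w}{v}$. A \emph{codimension filtration} is a flag
\[
K_\Q=F^0\supset F^1\supset F^2\supset F^3=0
\]
in which $F^1$ is a hyperplane, $F^2$ is a line, $\bl{F^1}{F^2}=0$ and
$(s-1)F^i\subset F^{i+1}$. If such a flag exists then $K$ is of \emph{surface
type}, meaning that $s$ is unipotent and $\rk(s-1)\le2$. Moreover $-\bl{-}{-}$
induces a nondegenerate symmetric \emph{intersection form} on $\Num=F^1/F^2$.
The model is the numerical Grothendieck group of a smooth projective surface
with its Euler form.

A basis of $K$ is \emph{exceptional} if its Gram matrix is upper unitriangular.
Written in terms of this matrix, the unipotency of $s$ is a Diophantine system
introduced by Bondal. In length 3 it is the Markov equation \cite{BoP,Markov}.
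In length 4 it was solved in \cite{dTVdB}: up to mutation one finds
$\PP^1\times\PP^1$ and an infinite series of \emph{numerical blowups} of
$\PP^2$. Belmans and Presotto \cite{BP} realized the new members of this series
by noncommutative surfaces.

The extension to higher rank was proposed in \cite{dTVdB}. The results of
Perling \cite{Perling}, Kuznetsov \cite{Kuz} and Harder--Thompson \cite{HT} in
this direction all require the intersection form to have signature $(1,*)$. For
a commutative surface this is the Hodge index theorem. From length 5 on it does
not follow from the equations (see \S\ref{sec:example}). To apply the numerical
theory to noncommutative surfaces one must therefore know that their lattices
are of surface type and satisfy the Hodge index theorem. This is the subject of
the present paper.

\medskip

For a graded algebra $A$, let $\qgr A$ be the category of finitely generated
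graded right modules modulo finite dimensional ones \cite{AZ}.

\begin{definition*}
A \emph{smooth noncommutative projective surface} is a category $X=\qgr A$ with
the following properties.
\begin{enumerate}
\item $A$ is a connected graded, left and right noetherian domain of
Gelfand--Kirillov dimension 3, which satisfies the Artin--Zhang condition $\chi$
on both sides. The grading is normalized so that $A_n\ne0$ for $n\gg0$.
\item There is an autoequivalence $\tau$ of $X$ with natural isomorphisms
\[
\Ext^i(M,N)\cong\Ext^{2-i}(N,\tau M)^*\qquad(i\in\Z).
\]
\end{enumerate}
\end{definition*}

This covers the smooth projective surfaces in the sense of Chan and Nyman
\cite{CN}. We write $K(X)_{\num}$ for the Grothendieck group of $X$ modulo the
radical of the Euler form, and $s$ for the automorphism induced by $\tau$. Our
main result is proved in \S\ref{sec:serre} and \S\ref{sec:hodge}.

\begin{maintheorem}\label{thA}
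Let $X$ be a smooth noncommutative projective surface such that
$K=K(X)_{\num}$ has finite rank. Let $U\subset K_\Q$ be the generalized
eigenspace of $s$ for the eigenvalue $1$.
\begin{enumerate}
\item There is an $m\ge1$ such that $(s^m-1)^3=0$.
\item The Serre lattice $K\cap U$ has a codimension filtration in which $F^1$
consists of the classes of rank zero. In particular it is of surface type.
\item The intersection form on $\Num=F^1/F^2$ has signature $(1,\dim\Num-1)$.
\end{enumerate}
\end{maintheorem}

The rank of $K$ is finite if $X$ has a full exceptional collection, and also if
$D^b(X)$ is smooth and proper as a dg category \cite{TV,Tab}. One cannot always
take $m=1$, as the polynomial ring with weights $(1,1,3)$ shows. If $s$ is
unipotent then $U=K_\Q$, and we obtain the following (see \S\ref{sec:bases}).

\begin{maintheorem}\label{thB}
Let $X$ be a smooth noncommutative projective surface for which $s$ is
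unipotent. By mutations and sign changes, every exceptional basis of
$K(X)_{\num}$ can be transformed into one with Gram matrix
\begin{equation}\label{eq:normal}
\left[\begin{array}{ccc|ccc}
1&&0&m_1&\cdots&m_1\\
&\ddots&&\vdots&&\vdots\\
0&&1&m_l&\cdots&m_l\\ \hline
&0&&&M_0&
\end{array}\right],\quad
M_0=\begin{bmatrix}1&3&6\\0&1&3\\0&0&1\end{bmatrix}
\text{ or }
\begin{bmatrix}1&2&2&4\\0&1&0&2\\0&0&1&2\\0&0&0&1\end{bmatrix},
\end{equation}
where $l\ge0$ and $m_i\ge0$. Thus $K(X)_{\num}$ is an iterated numerical blowup
of $K(\PP^2)$ or of $K(\PP^1\times\PP^1)$.
\end{maintheorem}

By \cite[\S5.2]{dTVdB} the canonical class $\omega$ of this lattice has square
$9-\sum m_i^2$, respectively $8-\sum m_i^2$. So Noether's formula takes the form
\[
\omega^2+\rk K(X)_{\num}=12-\textstyle\sum_i(m_i^2-1).
\]

\medskip

The use of the Euler form as a noncommutative intersection product is due to
Mori and Smith \cite{MS}. The Riemann--Roch and genus formulas were obtained by
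J{\o}rgensen \cite{J}. For commutative surfaces, parts (1) and (2) of
Theorem~\ref{thA} are in \cite{BoP,dTVdB}. For noncommutative surfaces given by
explicit constructions, such as those of Rains \cite{Rains}, the theorem can be
read off from a computation of the Grothendieck group. We know of no earlier
result for a general noncommutative surface.

Our proof is modelled on Grothendieck's \cite{Gr}, which applies Riemann--Roch
to $\O(lD)$ for a divisor $D$ of degree zero with $D^2>0$. Here there are no
tensor powers. We replace $\O(lD)$ by a twist of a right ideal, built through a
long chain of elementary modifications along curves. Each step is made at the
first twist for which Riemann--Roch guarantees a map. This keeps the accumulated
error linear in $l$, while the main term is quadratic. The other main ingredient
is a boundedness statement for classes of curves
(Proposition~\ref{prop:bounded}). It gives parts (1) and (2), and it controls
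the points of nonzero self-intersection which occur on noncommutative surfaces
\cite{SV,CN}.

We do not determine which sequences $(m_1,\dots,m_l)$ occur in
Theorem~\ref{thB}. For $l=1$ and $M_0$ of size 3, every $m_1\ge1$ occurs
\cite{BP}.

\section{Preliminaries}

Until the end of \S\ref{sec:hodge}, $X=\qgr A$ and $K$ are as in
Theorem~\ref{thA}, and $V=K_\Q$. The group $K$ is finitely generated because its
form is integral and nondegenerate. We denote an object and its class by the
same letter. We write $\O$ for the image of $A$, $H^i=\Ext^i(\O,-)$ and
$\hom=\dim\Hom$.

By \cite[\S7]{AZ}, all $\Ext$ groups in $X$ are finite dimensional, and for a
finitely generated module $M$ and $n\gg0$ we have $H^0(M(n))=M_n$ and
$H^i(M(n))=0$ for $i>0$. Every object is a quotient of a finite sum of objects
$\O(j)$. Serre duality gives
\begin{equation}\label{eq:RR}
\bl MN\le\hom(M,N)+\hom(N,\tau M).
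\end{equation}
Note also that $s$ is an isometry and commutes with every isometry of $K$.

\subsection{Rank and Hilbert polynomials}

Let $r(M)$ be the rank of $M$ over the graded quotient ring of $A$. We call $M$
\emph{torsion} if $r(M)=0$, and \emph{torsion free} if it has no nonzero torsion
subobject. For $n\gg0$, $M$ contains $\O(-n)^{r(M)}$ with torsion quotient. A
nonzero map between torsion free objects of rank one is injective.

Resolve $M$ by sums of objects $\O(j)$. For $n\gg0$ the group $\Ext^i(M,N(n))$
is then a subquotient of a finite sum of spaces $N_{n+j}$, with the $j$
independent of $n$. Hence for every $x\in V$ and $g\ge 0$, as $n\to\infty$,
\begin{equation}\label{eq:growth}
\dim N_n=O(n^g)\quad\Longrightarrow\quad\bl{x}{N(n)}=O(n^g).
\end{equation}
As $A$ has polynomial growth, the eigenvalues of the shift $M\mapsto M(1)$ on
$K$ have absolute value at most 1. By Kronecker's theorem they are roots of
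unity. Fix $p\ge1$ such that $A_n\neq0$ for all $n\ge p$ and such that the
isometry
\[
t=1+u:\ M\mapsto M(p)
\]
of $K$ is unipotent.

\begin{lemmas}\label{lem:rank}
The rank factors through $K$. The subspace $F=\ker r\subset V$ is spanned by
torsion objects and equals $\ker u^2$. We have $r\circ s=r$, and there is a
$\pi\in V$ with $s\pi=\pi$, $u\pi=0$ and $\bl x\pi=\bl\pi x=r(x)$ for all $x$.
\end{lemmas}

\begin{proof}
For each $j$, $\dim A_{pn+j}=\bl{\O}{t^n\O(j)}$ is a polynomial in $n$ for
$n\gg0$. Since $A$ is a domain, $\dim A_a\le\dim A_b$ if $b-a\ge p$. So these
polynomials have a common leading term. The Gelfand--Kirillov dimension being 3,
it is $\gamma n^2$ with $\gamma>0$. It follows that $A/aA$ has at most linear
growth for homogeneous $a\ne0$, and hence so has every torsion module. Thus
$\bl{\O}{t^nM}=\gamma r(M)n^2+O(n)$, and $r$ factors through $K$.

The class $M-r(M)\O$ is a combination of torsion objects, so these span $F$. By
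\eqref{eq:growth} we have $u^2F=0$, whereas $\bl{\O}{u^2\O}=2\gamma$. So
$F=\ker u^2$. In particular $s$ preserves $F$ and $r\circ s=\pm r$. The sign is
positive since $r(\tau\O)\ge0$.

Put $\pi=u^2\O/2\gamma$. Then $u\pi=0$ because $u\O\in F$. As $t$ is an isometry
we have $\bl F\pi=0$, and so $\bl x\pi=r(x)$. From $r\circ s=r$ we get
$s\pi=\pi$, and then $\bl\pi x=\bl{x}{s\pi}=r(x)$.
\end{proof}

\subsection{Points and curves}

For $x\in F$ put
\[
\eps(x)=\sum_{j=0}^{p-1}\bl{\O(-j)}{x},\qquad d(x)=\eps(ux).
\]
If $M$ is torsion and $n\gg0$ then
\begin{equation}\label{eq:hilb}
\sum_{j=0}^{p-1}\dim H^0(M(pn+j))=\eps(t^nM)=\eps(M)+n\,d(M).
\end{equation}
So $d(M)$ is a nonnegative integer. We say that a torsion object $M$ is
\begin{itemize}
\item \emph{zero-dimensional} if $d(M)=0$;
\item \emph{pure} if it has no nonzero zero-dimensional subobject;
\item \emph{critical} if $d(M)>0$ and all its proper quotients are
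zero-dimensional.
\end{itemize}
By \eqref{eq:growth}, $M$ is zero-dimensional if and only if $uM=0$. Hence
$\tau$ preserves all three properties. If $T\neq0$ is zero-dimensional then
$\eps(T)>0$ and $\bl{\O}{T}\ge0$. In particular $T$ has finite length.

Critical objects are pure. A pure object $M\neq0$ has a critical quotient, namely
the quotient by a subobject which is maximal subject to $d(M/M')>0$. By induction
on $d(M)$, it has a finite filtration with critical factors.

The next lemma is proved in \cite{CN} under stronger hypotheses on $A$.

\begin{lemmas}\label{lem:depth}
If $T$ is zero-dimensional then $\Ext^1(T,\O(j))=0$ for all $j$.
\end{lemmas}

\begin{proof}
We may assume that $T=P$ is simple and $j=0$. If $P(n)\cong P$ for some $n>0$,
then for $l\gg0$
\[
\Ext^1(P,\O)\cong\Ext^1(P,\O(-ln))\cong H^1((\tau P)(ln))^*=0.
\]
So assume that the shifts of $P$ are pairwise non-isomorphic.

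We first show that $\Ext^1(P,\O(n))=0$ for $n\gg0$. Otherwise infinitely many
shifts of $P$ have a nonsplit extension by $\O$. Adding such extensions gives
torsion free objects $E\supset\O$ with $E/\O$ zero-dimensional of arbitrarily
large length. Let $p\le j<2p$. The proof of Lemma~\ref{lem:rank} gives
$d(\O(j)-\O)=2\gamma j$. A nonzero map $\O(j)\to E$ would thus have a cokernel
with $d<0$, so there is none. By \eqref{eq:RR},
\[
\bl{\O(j)}{E}\le\hom(E,\tau(\O(j)))\le\hom(\O,\tau(\O(j))).
\]
Summing over these $j$ bounds $\eps(E/\O)$, which is a contradiction.

Now suppose that $0\to\O\to E\to P\to0$ is nonsplit, so that $E$ is torsion free.
Fix a large $n_0$. For $n\ge n_0$, left multiplication by $a\in A_n$ extends
uniquely to a map $\tilde a:E\to\O(n)$. Given $x:\O(-j)\to E$ with $j\ge 0$, the
rule $a\mapsto\tilde ax$ is a map of left modules $A_{\ge n_0}\to A$ of degree
$j$. By the left $\chi$ condition, $\Ext^1_{A^{\mathrm{op}}}(A/A_{\ge n_0},A)$ is
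finite dimensional. So for $j\gg0$ there is a $y\in A_j$ with $\tilde ax=ay$ for
all $a$. As $\tilde a$ is injective for $a\neq0$, we get $x=y$. Hence
$H^0(E(j))=H^0(\O(j))$ for $j\gg0$, which contradicts $P\ne0$.
\end{proof}

\section{Boundedness for classes of curves}

\subsection{Effective classes}

Let $\Lambda\subset K$ be the subgroup generated by the $\O(pn)$, $n\in\Z$.

\begin{lemmas}\label{lem:effective}
Every $x\in K$ can be written as $G+y$ with $G$ pure and $y\in\Lambda$. The
critical objects span $F$.
\end{lemmas}

\begin{proof}
The elements of the form $G+y$ form a monoid. If $E$ is torsion free then
$E/\O(-pn)^{r(E)}$ is pure by Lemma~\ref{lem:depth}, so the monoid contains $E$.
For the same reason $\O(pn)/\O(j)$ is pure, so the monoid contains $-\O(j)$. An
exact sequence $0\to E\to\bigoplus_i\O(j_i)\to M\to0$ now shows that it contains
$-M$ for every object $M$. Applying this to $E$, we see that it contains $M$ as
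well.

For the last claim note that $\Lambda\cap F$ is generated by the pure objects
$\O(pn+p)/\O(pn)$.
\end{proof}

\subsection{Maps between critical objects}

We use Hopf's lemma in the way it is used to prove Clifford's theorem. It states
that if $W_1,W_2\neq0$ and a linear map $W_1\otimes W_2\to W_3$ kills no nonzero
pure tensor, then $\dim W_3\ge\dim W_1+\dim W_2-1$. This holds because the
projectivized kernel misses the Segre variety.

\begin{lemmas}\label{lem:hopf}
Let $G$ and $Q$ be critical.
\begin{enumerate}
\item If $\Hom(G,Q)\ne0$ then $uG=uQ$ and $\hom(G,Q)\le1+\eps(Q)-\eps(G)$.
\item If $\bl{G}{uQ}>0$ then $uQ=uG$ or $uQ=suG$.
\end{enumerate}
\end{lemmas}

\begin{proof}
A nonzero map $G\to Q$ is injective with zero-dimensional cokernel. So $uG=uQ$,
and in particular $d(G)=d(Q)$. For $n\gg0$ apply Hopf's lemma to
\[
\Hom(G,Q)\otimes\bigoplus_{j=0}^{p-1}H^0(G(pn+j))\longrightarrow
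\bigoplus_{j=0}^{p-1}H^0(Q(pn+j))
\]
and use \eqref{eq:hilb}. This proves (1). In (2) we have $\bl{G}{Q(pn)}>0$ for
$n\gg0$. By \eqref{eq:RR} there is a nonzero map $G\to Q(pn)$ or
$Q(pn)\to\tau G$, and we apply (1).
\end{proof}

\begin{propositions}\label{prop:bounded}
For every $\delta$, the classes of the critical objects $Q$ with $d(Q)\le\delta$
lie in finitely many $t$-orbits in $K$.
\end{propositions}

\begin{proof}
By \eqref{eq:hilb} we may shift $Q$ so that $0\le\eps(Q)<\delta$. We show that the
classes of such $Q$ form a bounded subset of $K$.

For a fixed critical $G$, the number $\bl GQ$ is bounded above by \eqref{eq:RR}
and Lemma~\ref{lem:hopf}(1). The same then holds for a fixed pure $G$. Next,
\[
\bl{\O(pn)}{Q}=\bl{\O}{Q}-n\bl{\O}{uQ}\qquad\text{and}\qquad
0\le\bl{\O}{uQ}\le d(Q).
\]
So $\bl yQ$ is bounded for a fixed $y\in\Lambda\cap F$. By
Lemma~\ref{lem:effective}, $\bl xQ$ is bounded above for each $x\in K\cap F$.
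Replacing $x$ by $-x$, it is bounded below too. Finally $\eps(Q)$ is bounded, and
it is the pairing of $Q$ with a class of nonzero rank. We conclude by
nondegeneracy.
\end{proof}

\section{The Serre automorphism}\label{sec:serre}

\subsection{Quasi-unipotency}

\begin{propositions}\label{prop:qu}
There is an $m\ge1$ such that $(s^m-1)F\subset uF$ and $(s^m-1)uF=0$. Hence
$(s^m-1)^3=0$ on $V$.
\end{propositions}

\begin{proof}
Choose finitely many elements of $K\cap F$ which span $F$ and are closed under
negation. Write each of them as $G+y$ using Lemma~\ref{lem:effective}. Filter
these objects $G$, and let $\mathcal G$ be the resulting finite set of critical
factors.

Let $Q$ be critical with $uQ\notin\Q\pi$. Since $F^\perp=\Q\pi$, one of the chosen
elements pairs positively with $uQ$. We have $\bl{y}{uQ}=0$ for
$y\in\Lambda\cap F$, so $\bl{G}{uQ}>0$ for some $G\in\mathcal G$. By
Lemma~\ref{lem:hopf}(2), $uQ$ belongs to a finite set independent of $Q$.

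It follows that for any critical $Q$ the classes $s^iuQ$, $i\in\Z$, take finitely
many values. Indeed, either they are all equal to one multiple of $\pi$, or none
of them is a multiple of $\pi$. Hence $d(\tau^iQ)$ is bounded. By
Proposition~\ref{prop:bounded} there are $a>0$ and $b$ with
$s^aQ=t^bQ=Q+b\,uQ$. As finitely many critical objects span $F$, we find an $m$
with $(s^m-1)F\subset uF$. Then $(s^m-1)uF\subset u^2F=0$. The last claim follows
from $(s-1)V\subset F$.
\end{proof}

This proves Theorem~\ref{thA}(1).

\subsection{The unipotent part}

Write $V=U\oplus U'$, where $U'$ is the $s$-stable complement of $U$. The summands
are $t$-stable and orthogonal to each other on both sides. We have $\pi\in U$ and
$U'\subset F$. Denote the projection onto $U$ by $x\mapsto\bar x$, and put
\[
F^1=F\cap U,\qquad F^2=\Q\pi.
\]
We will need to express this projection as an average with positive weights. Put
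\[
\Phi=\frac1{m^2}\Big(\sum_{a=0}^{m-1}s^a\Big)\Big(\sum_{a=0}^{m-1}s^{-a}\Big)
=\sum_{|a|<m}w_as^a,\qquad w_a=\frac{m-|a|}{m^2}.
\]
Since $(s^m-1)^2F=0$, we have $\Phi U'=0$ and $(s-1)^2F^1=0$. The Laurent
polynomial $\Phi-1$ is divisible by $(s-1)^2$. Therefore
\begin{equation}\label{eq:average}
\bar x=\sum_{|a|<m}w_as^ax\qquad(x\in F).
\end{equation}

\begin{propositions}\label{prop:type}
We have $uF^1\subset F^2$ and $(s-1)F^1\subset F^2$.
\end{propositions}

\begin{proof}
On $uF^1$ the operator $s$ is unipotent and of finite order, hence trivial. So for
$x,y\in F^1$,
\[
\bl{x}{uy}=-\bl{ux}{y}=-\bl{y}{sux}=-\bl{y}{ux}.
\]
Suppose that this antisymmetric form is nonzero. Then there are critical $G$ and
$Q$ with $\bl{\bar G}{u\bar Q}>0$. By \eqref{eq:average}, $\bl{\tau^aG}{uQ}>0$ for
some $a$. By Lemma~\ref{lem:hopf}(2), $uQ=s^buG$ for some $b$. Thus
$u\bar Q=u\bar G$ and $\bl{\bar G}{u\bar Q}=\bl{\bar G}{u\bar G}=0$, a
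contradiction.

So $uF^1$ lies in the orthogonal of $F^1$ in $U$, which is $F^2$. By
Proposition~\ref{prop:qu}, $(s^m-1)F^1\subset F^2$. On $F^1/F^2$ the operator $s$
is therefore unipotent and of finite order, hence trivial.
\end{proof}

This proves Theorem~\ref{thA}(2).

\subsection{Chern classes and degrees}

For $x\in F$ let $c(x)\in\Num$ be the image of $\bar x$. By
Proposition~\ref{prop:type} we have $c(sx)=c(tx)=c(x)$. For torsion objects $M$
and $N$, \eqref{eq:average} gives
\begin{equation}\label{eq:intersection}
c(M)\cdot c(N)=-\sum_aw_a\bl{\tau^aM}{N}=-\sum_aw_a\bl{N}{\tau^aM}.
\end{equation}
Define
\[
h=c(u\O),\qquad\deg x=h\cdot c(x)\quad(x\in F),\qquad
\psi(x)=\sum_aw_a\bl{\tau^a\O}{x}\quad(x\in V).
\]
Thus $h$ is the hyperplane class and $\psi$ is an averaged Euler characteristic.
For $x\in F$ we have $\psi(x)=\bl{\O}{\bar x}$ and
$\deg x=-\bl{u\O}{\bar x}=\bl{\O}{u\bar x}$. Hence
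\begin{equation}\label{eq:twist}
\begin{gathered}
t^n\bar x=\bar x+n(\deg x)\pi,\qquad\psi(t^nx)=\psi(x)+n\deg x,\\
c(t^n\O-\O)=nh,\qquad\psi(t^n\O)=\tfrac12n^2h^2+O(n).
\end{gathered}
\end{equation}
For a torsion object $M$,
\[
p\deg M=\eps(u\bar M)=\sum_aw_a\,d(\tau^aM)\ge d(M)/m.
\]
So $\deg M>0$ unless $M$ is zero-dimensional. In particular
$h^2=\deg(\O(p)/\O)>0$. A zero-dimensional object $T$ has $\deg T=0$ and
$\psi(T)\ge0$.

A pure object of bounded degree has a bounded number of critical factors, each
with bounded $d$. So Proposition~\ref{prop:bounded} yields the following.

\begin{corollarys}\label{cor:finite}
As $Q$ runs through the pure objects of degree at most $\delta$, the class $c(Q)$
takes only finitely many values.\qed
\end{corollarys}

\section{The Hodge index theorem}\label{sec:hodge}

We prove Theorem~\ref{thA}(3) in three steps.
\begin{enumerate}
\item We show that zero-dimensional objects span a negative definite subspace of
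$\Num$.
\item We construct quotients of $\O$ whose Euler characteristic is at most what
the genus formula predicts, up to a linear error.
\item We apply Riemann--Roch to the corresponding ideals.
\end{enumerate}

\subsection{Classes of points}

Let $\Num_0\subset h^\perp$ be the span of the classes $c(T)$ with $T$
zero-dimensional.

\begin{lemmas}\label{lem:points}
The intersection form is negative definite on $\Num_0$.
\end{lemmas}

\begin{proof}
Choose simple zero-dimensional objects $P_i$ whose classes $c(P_i)$ form a basis
of $\Num_0$. For $i\ne j$, $P_j$ is not isomorphic to any $\tau^aP_i$. So
$c(P_i)\cdot c(P_j)\ge0$ by \eqref{eq:RR} and \eqref{eq:intersection}.

Suppose the largest eigenvalue of the matrix $(c(P_i)\cdot c(P_j))_{ij}$ is
nonnegative. By the Perron--Frobenius theorem it has an eigenvector $(y_i)_i$ with
nonnegative entries. The real class $y=\sum y_ic(P_i)$ is nonzero and satisfies
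$y\cdot c(P_i)\ge0$ for all $i$. By Lemma~\ref{lem:effective} there is a pure $Q$
with $y\cdot c(Q)\ne0$.

Assume $y\cdot c(Q)>0$. Then $c(P_i)\cdot c(Q)>0$ for some $i$, so
$\bl{\tau^aP_i}{Q}<0$ for some $a$. Hence there is a nonsplit extension
$0\to Q\to Q'\to\tau^aP_i\to0$. The object $Q'$ is pure, with
$c(Q')=c(Q)+c(P_i)$ and $y\cdot c(Q')>0$.

Assume $y\cdot c(Q)<0$. Then $\bl{Q}{\tau^aP_i}>0$ for some $i$ and $a$. Since
$\tau Q$ is pure, \eqref{eq:RR} gives a surjection $Q\to\tau^aP_i$. Its kernel $Q'$
is pure, with $c(Q')=c(Q)-c(P_i)$ and $y\cdot c(Q')<0$.

In either case the step can be repeated indefinitely. As the $c(P_i)$ are linearly
independent, we obtain pure objects of the same degree with infinitely many
different classes. This contradicts Corollary~\ref{cor:finite}.
\end{proof}

\subsection{Elementary modifications}

\begin{lemmas}\label{lem:genus}
Let $G\neq0$ be pure and assume that $B=c(G)$ is orthogonal to $\Num_0$. Then there
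are torsion quotients $Q_l$ of $\O$, for $l\ge1$, such that
\[
c(Q_l)\equiv lB\bmod\Num_0\qquad\text{and}\qquad
\psi(Q_l)\le-\tfrac12l^2B^2+O(l).
\]
\end{lemmas}

\begin{proof}
Let $G_1,\dots,G_\nu$ be the critical factors in a filtration of $G$, and extend
the list by $G_{j+\nu}=G_j$. We construct a chain
$\O=M_0\supset M_1\supset\cdots$ of objects of rank one. Put $q_j=c(\O/M_j)$. In
what follows, $O(1)$ denotes a quantity bounded independently of $j$.

Suppose $M_{j-1}$ is given. By \eqref{eq:twist} there is an $n\in\Z$ with
\begin{equation}\label{eq:choice}
0<\bl{M_{j-1}}{t^n\bar G_j}\le\deg G_j.
\end{equation}
By \eqref{eq:average} there is an $a$ with $|a|<m$ such that the critical object
$H=(\tau^aG_j)(pn)$ satisfies $\bl{M_{j-1}}{H}>0$. As $\tau M_{j-1}$ is torsion
free, \eqref{eq:RR} gives a nonzero map $M_{j-1}\to H$. Let $M_j$ be its kernel and
$I_j$ its image.

The quotient $H/I_j$ is zero-dimensional. So $c(I_j)\equiv c(G_j)$ modulo $\Num_0$,
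and $\psi(I_j)\le\psi(H)$. By Corollary~\ref{cor:finite} we also have
$c(I_j)=O(1)$. The class $(s^a-1)\bar G_j$ is one of finitely many multiples of
$\pi$, so
\[
\psi(H)=\bl{\O}{t^n\bar G_j}+O(1)
=\bl{M_{j-1}}{t^n\bar G_j}+\bl{\O/M_{j-1}}{t^n\bar G_j}+O(1).
\]
Using \eqref{eq:choice} we find
\begin{equation}\label{eq:step}
\psi(I_j)\le-q_{j-1}\cdot c(G_j)+O(1).
\end{equation}

For $i\nu<j\le(i+1)\nu$ we have $q_{j-1}=q_{i\nu}+O(1)$. Moreover
$q_{i\nu}\equiv iB$ modulo $\Num_0$. Summing \eqref{eq:step} over these $j$, and
using $B\perp\Num_0$, we get
\[
\psi(M_{i\nu}/M_{(i+1)\nu})\le-q_{i\nu}\cdot B+O(1)=-iB^2+O(1).
\]
Now sum over $0\le i<l$ and put $Q_l=\O/M_{l\nu}$.
\end{proof}

\subsection{Proof of Theorem \ref{thA}(3)}

The intersection form is nondegenerate and $h^2>0$. So it suffices to show that
there is no $D\in\Num$ with $D\cdot h=0$ and $D^2>0$. Suppose there is one. By
Lemma~\ref{lem:points}, orthogonal projection onto $\Num_0^\perp$ preserves both
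conditions. We may thus assume $D\perp\Num_0$.

After replacing $D$ by a multiple, Lemma~\ref{lem:effective} gives a pure $G$ and
an integer $b$ with
\[
B=c(G)=D+bh.
\]
Then $B\perp\Num_0$, $B^2=D^2+b^2h^2$ and $B\cdot h=bh^2$. In particular $G\ne0$.
Take $Q_l$ as in Lemma~\ref{lem:genus} and put
\[
L_l=\ker(\O\to Q_l)(plb).
\]
This is torsion free of rank one. By \eqref{eq:twist},
$c(L_l-\O)\equiv-lD$ modulo $\Num_0$, and
\begin{align*}
\psi(L_l)&=\psi(t^{lb}\O)-\psi(Q_l)-lb\deg Q_l\\
&\ge\tfrac12l^2b^2h^2+\tfrac12l^2B^2-l^2b^2h^2+O(l)=\tfrac12l^2D^2+O(l).
\end{align*}
So for each large $l$ there is an $a$ with $|a|<m$ and $\bl{\tau^a\O}{L_l}>0$. By
\eqref{eq:RR} there is a nonzero map $\tau^a\O\to L_l$ or $L_l\to\tau^{a+1}\O$. It
is injective with torsion cokernel. Divide this cokernel by its maximal
zero-dimensional subobject. The result is a pure object $R_l$ with
\[
c(R_l)\equiv\pm lD+O(1)\bmod\Num_0.
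\]
Then $\deg R_l$ is bounded while $D\cdot c(R_l)$ is not. This contradicts
Corollary~\ref{cor:finite}.\qed

\section{Exceptional bases}\label{sec:bases}

In this section $K$ is any Serre lattice of rank $n$ with a codimension
filtration. Let $r:K\to\Z$ be a surjection which vanishes on $F^1\cap K$. The form
is symmetric on $F^1$, so there is a linear function $\lambda$ with
\begin{equation}\label{eq:anti}
\bl vw-\bl wv=r(v)\lambda(w)-r(w)\lambda(v).
\end{equation}
A mutation replaces two consecutive members $(v,w)$ of an exceptional basis by
$(w-\bl vwv,v)$ or by $(w,v-\bl vww)$. The rule $e_{i+n}=s^{-1}e_i$ extends an
exceptional basis to a helix. Any $n$ consecutive members of the helix form an
exceptional basis in the same mutation class \cite[\S4]{dTVdB}.

\subsection{Reduction to normal form}

Theorem~\ref{thB} follows from Theorem~\ref{thA} and the next proposition. The
reduction to length at most 4 is due to Perling \cite{Perling} and Kuznetsov
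\cite[\S4]{Kuz}; see also \cite[Theorem~3.12]{HT}. We include a short proof of the
exact statement we need, based on the vectors $T_i$ used in \cite[\S6]{dTVdB}.

\begin{propositions}
If $\Num$ has signature $(1,n-3)$, then every exceptional basis of $K$ can be
transformed by mutations and sign changes into one with Gram matrix
\eqref{eq:normal}. Its first $l$ members have rank $0$ and the others have rank
$1$.
\end{propositions}

\begin{proof}
We use induction on $n\ge3$. If $n=3$ the Gram matrix solves the Markov equation
\cite{BoP}. The solution is nonzero because $F^2$ is isotropic. By Markov's theorem
\cite{Markov} it is equivalent to the first matrix $M_0$. Being $s$-invariant, $r$
equals $(1,1,1)$ after a global sign change. Now let $n\ge4$.

\emph{Case 1: some equivalent basis has a member $f$ of rank zero.} Move $f$ to the
first position and let $K'$ be the span of the other members. This is the numerical
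blowdown of \cite[\S5.4]{dTVdB}. It inherits a codimension filtration, and $\Num$ is
the orthogonal sum of $\Num(K')$ and $\Q f$, with $f\cdot f=-1$. So the induction
hypothesis applies to $K'$. By \eqref{eq:anti}, $\bl fx=-\lambda(f)r(x)$ for
$x\in K'$. Changing the sign of $f$ if necessary, we obtain \eqref{eq:normal}.

\emph{Case 2: all members of all equivalent bases have nonzero rank.} Choose an
equivalent basis with all $r_i=r(e_i)$ positive and $\sum r_i$ minimal, and extend
it to a helix. Put $a_i=\bl{e_i}{e_{i+1}}$, and let $T_i\in\Num$ be the image of
$e_{i+1}/r_{i+1}-e_i/r_i$. These depend only on $i\in\Z/n$. Exceptionality gives
\[
T_i^2=\frac{a_i}{r_ir_{i+1}}-\frac1{r_i^2}-\frac1{r_{i+1}^2},\qquad
T_i\cdot T_{i+1}=\frac1{r_{i+1}^2},\qquad
T_i\cdot T_j=0\quad(j\ne i,i\pm1).
\]
If $a_i>0$, minimality forces $a_ir_i\ge2r_{i+1}$ and $a_ir_{i+1}\ge2r_i$. Then
$a_i\ge2$ and $T_i^2\ge0$, and $T_i^2=0$ only if $a_i=2$ and $r_i=r_{i+1}$.

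Suppose that $n-2$ consecutive $a_i$ are nonpositive, say $a_1,\dots,a_{n-2}$. The
vectors $T_1,\dots,T_{n-2}$ are linearly independent, as one sees by pairing a
relation whose last term is $T_i$ with $T_{i+1}$. So they form a basis of $\Num$.
Their Gram matrix $(g_{ij})$ has nonnegative off-diagonal entries, and its $i$-th
row sum $g_i$ is at most $a_i/(r_ir_{i+1})\le0$. Hence
\[
\sum_{i,j}g_{ij}x_ix_j=\sum_ig_ix_i^2-\sum_{i<j}g_{ij}(x_i-x_j)^2\le0
\]
for all $x$, contrary to the hypothesis on the signature.

So there are distinct nonadjacent $i,j\in\Z/n$ with $a_i,a_j>0$. The nonzero vectors
$T_i$ and $T_j$ are orthogonal and have nonnegative squares. In signature $(1,n-3)$
they must be isotropic and proportional. Then $T_j\cdot T_{i\pm1}\ne0$, which forces
$n=4$. After rotating we have $a_1=a_3=2$, $r_1=r_2=\alpha$ and $r_3=r_4=\beta$. By
\eqref{eq:anti},
\[
\bl{e_1}{e_3}=a_2+2\beta/\alpha,\qquad\bl{e_2}{e_4}=a_2+2\alpha/\beta.
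\]
So $2\beta/\alpha$ and $2\alpha/\beta$ are positive integers with product 4. The
invertible moves
\[
(e_1,e_2)\mapsto(2e_1-e_2,e_1),\qquad(e_3,e_4)\mapsto(e_4,2e_4-e_3)
\]
preserve the ranks and add these integers to $a_2$. Minimality excludes the value
$a_2=1$. Hence $\alpha=\beta$ and we can arrange that $a_2=0$. As $r$ is surjective,
$\alpha=1$. By \eqref{eq:anti} the Gram matrix is the second matrix $M_0$.
\end{proof}

\subsection{Solutions which do not come from surfaces}\label{sec:example}

Consider the lattice with Gram matrix
\[
M=\begin{bmatrix}
1&4&4&8&12\\
0&1&4&12&20\\
0&0&1&4&8\\
0&0&0&1&4\\
0&0&0&0&1
\end{bmatrix}.
\]
It satisfies \eqref{eq:anti} with $r=(1,2,1,1,1)$ and $\lambda=(0,4,4,8,12)$. The
vector $z=(1,-2,5,-3,1)$ has $r(z)=\lambda(z)=0$ and $\bl{-}{z}=r$. So $F^1=\ker r$
and $F^2=\Q z$ form a codimension filtration. In particular $M$ solves Bondal's
equations and is of surface type.

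However, $e_2-2e_1$ and $e_4-e_3$ define orthogonal classes in $\Num$ with squares 3
and 2. The codimension filtration is unique, since $(s-1)^2\ne0$
\cite[\S3.3]{dTVdB}. (Indeed $\omega=-\sum T_i$, and the formulas for $T_i\cdot T_j$
above give $\omega^2=16$.) By Theorem~\ref{thA}, $M$ is not the Euler form of any
smooth noncommutative projective surface. Orthogonal sums with copies of the matrix
$[1]$ give such examples in every length $n\ge5$.

\end{document}
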